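\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ba}{\backslash}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Measures of maximal entropy for geodesic flows in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric space of non-compact type and $\Ga$ a Zariski dense discrete group of isometries of $X$. We show that the topological entropy of the geodesic flow of $\Ga\ba X$ is the critical exponent of $\Ga$. A measure of maximal entropy exists if and only if $\Ga$ is virtually a product of a lattice and of rank one groups with finite Bowen-Margulis-Sullivan measure. In every other case, invariant measures whose entropy tends to the maximum lose all of their mass. This extends the theorem of Otal-Peign\'e \cite{OP} to arbitrary rank. The proof shows that maximal entropy for a single flow forces invariance under a maximal split torus, which brings the problem within reach of the method of Fr\k{a}czyk-Lee \cite{FL}.
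\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a closed negatively curved manifold has a unique measure of maximal entropy. Knieper extended this classical fact to compact non-positively curved manifolds of rank one \cite{Kn1} and to compact locally symmetric spaces of higher rank \cite{Kn2}. On a non-compact manifold, entropy can be carried off to infinity and such a measure need not exist. In negative curvature, Otal and Peign\'e \cite{OP} determined exactly when it does.

For higher rank locally symmetric spaces of infinite volume, to our knowledge neither the value of the entropy nor the existence of a maximizing measure was known. In this paper we settle both questions for all Zariski dense discrete subgroups.

\subsection*{The problem in rank one}
Let $X$ be a symmetric space of non-compact type, $G$ the identity component of its isometry group, and $\Ga<G$ a Zariski dense discrete subgroup. The \emph{critical exponent} $\delta$ is the abscissa of convergence of $\sum_{\ga\in\Ga}e^{-s\,d(o,\ga o)}$, where $o\in X$. By the \emph{topological entropy} of a flow we mean the supremum of the entropies of its invariant Borel probability measures. A \emph{measure of maximal entropy} is one that attains this supremum.

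\begin{thm}[Otal-Peign\'e]
If $X$ has rank one and $\Ga$ is torsion-free, the geodesic flow on $\Ga\ba T^1X$ has topological entropy $\delta$. It has a measure of maximal entropy if and only if the Bowen-Margulis-Sullivan measure is finite.
\end{thm}

\subsection*{Finite BMS measures in higher rank}
Let $A$ be a maximal real split torus of $G$ and $MA$ its centralizer, with $M$ compact. In any rank, Bowen-Margulis-Sullivan (BMS) measures are $MA$-invariant measures on $\Ga\ba G$ built from conformal measures on the boundary (see Section \ref{sec.pre}).

\begin{dfn}
We say that $\Ga$ is \emph{of product type} if $G=G_0\times G_1\times\dots\times G_q$ and $\Ga$ is commensurable with $\Ga_0\times\Ga_1\times\dots\times\Ga_q$, where
\begin{enumerate}
\item $\Ga_0$ is a lattice in $G_0$, which may be trivial;
\item for $i\ge1$, $G_i$ is simple of rank one and $\Ga_i<G_i$ is a Zariski dense discrete subgroup with a finite BMS measure.
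\end{enumerate}
\end{dfn}

\begin{thm}[Fr\k{a}czyk-Lee \cite{FL}]\label{thm.FL}
If $\Ga\ba G$ carries a finite BMS measure, then $\Ga$ is of product type.
\end{thm}

Their idea is to play the Zariski density of the limit set against the product structure of the leafwise measures of a finite $A$-invariant measure, and then to apply the high entropy method of \cite{EK,EKL}. This needs invariance under all of $A$. A measure of maximal entropy is only assumed to be invariant under a one-parameter subgroup, which moreover may be singular.

\subsection*{Measures of maximal entropy in higher rank}
A sequence of probability measures $\mu_n$ \emph{escapes to infinity} if $\mu_n(C)\to0$ for every compact set $C$. Here is our main result.

\begin{thm}\label{thm.main}
The geodesic flow on $\Ga\ba T^1X$ has topological entropy $\delta$.
\begin{enumerate}
\item If $\Ga$ is of product type, the flow has a unique measure of maximal entropy.
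\item Otherwise it has none. Moreover, every sequence of invariant probability measures whose entropies tend to $\delta$ escapes to infinity.
\end{enumerate}
\end{thm}

In particular, lattices are detected by the ergodic theory of the geodesic flow alone.

\begin{cor}
Suppose that $X$ has no rank one factor. Then the geodesic flow of $\Ga\ba X$ has a measure of maximal entropy if and only if $\Ga\ba X$ has finite volume.
\end{cor}

The same holds for Weyl chamber flows. Let $\LL$ be the limit cone of $\Ga$ and $\psi_\Ga$ its growth indicator.

\begin{thm}\label{thm.dir}
Let $v\in\inte\LL$. The flow $\exp(tv)$ on $\Ga\ba G/M$ has topological entropy $\psi_\Ga(v)$, and statements $(1)$ and $(2)$ of Theorem \ref{thm.main} hold for it, with $\psi_\Ga(v)$ in place of $\delta$.
\end{thm}

We also obtain an entropy version of the classification of convex cocompact groups by Kleiner-Leeb \cite{KL} and Quint \cite{Q3}.

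\begin{cor}\label{cor.cpt}
If some compact subset of $\Ga\ba T^1X$ is invariant under the geodesic flow and has topological entropy $\delta$, then $\Ga$ is commensurable with a product of a cocompact lattice and convex cocompact subgroups of rank one factors.
\end{cor}

\begin{rmk}
Anosov and relatively Anosov subgroups do have measures of maximal entropy for certain auxiliary flows, obtained by dividing out a hyperplane of $A$; see Kim-Oh \cite{KO}. Our results show that for these groups the homogeneous flows behave in the opposite way once the rank is at least two. Theorem \ref{thm.dir} makes no claim about directions on the boundary of $\LL$.
\end{rmk}

\subsection*{Idea of the proof}
There are three steps.

First we prove the variational principle. The lower bound comes from a Cantor set of bounded orbits, in the spirit of Bishop-Jones \cite{BJ}, built from Schottky semigroups as in \cite{Ben1,Q1}. In higher rank the orbits must be steered so that they do not drift transversally to the flow.

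Next we show that a limit $\mu$ of measures of almost maximal entropy has conformal measures as its stable and unstable leafwise measures. In rank one, the corresponding statement for a maximizing measure is the core of \cite{OP}. We use a quantitative inequality that survives loss of mass, similar in form to the effective uniqueness theorems of Kadyrov \cite{Ka} and R\"uhr \cite{Ru}.

Finally, such a $\mu$ is invariant under the holonomies along stable-unstable quadrilaterals. Holonomy groups of this kind were used for BMS measures in \cite{Wi,BLLO}. If the flow is regular, we deduce that $\mu$ is $A$-invariant, so that Theorem \ref{thm.FL} applies. If it is singular, we again combine Zariski density with the product structure of leafwise measures, following the idea of \cite{FL}. Zariski density makes $\mu$ invariant under a non-compact simple group centralizing the flow. The product structure then gives a nearby flow more entropy than $\psi_\Ga$ allows.

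\subsection*{Outline of the paper}
Section \ref{sec.pre} recalls conformal and leafwise measures. Section \ref{sec.ent} contains the variational principle (Propositions \ref{prop.up} and \ref{prop.low}) and the quantitative inequality (Proposition \ref{prop.def}). In Section \ref{sec.proof} we classify the limit measures (Proposition \ref{prop.rig}) and prove the theorems.

\section{Preliminaries}\label{sec.pre}

The group $G$ is a direct product of non-compact simple groups with trivial center. Let $K$ be the stabilizer of $o$, $G=K\exp(\fa^+)K$ a Cartan decomposition, and $\kappa:G\to\fa^+$ the Cartan projection. We give $\fa$ the norm with $\|\kappa(g)\|=d(o,go)$. Recall that $\|\kappa(g_1gg_2)-\kappa(g)\|\le\|\kappa(g_1)\|+\|\kappa(g_2)\|$. Let $\mathrm i$ be the opposition involution.

Put $Y=\Ga\ba G$. A measure $\mu$ on $Y$ corresponds to a $\Ga$-invariant measure $\tilde\mu$ on $G$. For $0\ne v\in\fa^+$ and $a=\exp v$, set
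$$
L=Z_G(v),\qquad U^\pm=\{g: a^kga^{-k}\to e\text{ as }k\to\pm\infty\},\qquad Q^\pm=LU^\pm .
$$
We call $U^+$ the \emph{unstable group} of $a$. When $v$ is regular, $L=MA$ and we write $N^\pm,P^\pm$ for $U^\pm,Q^\pm$. Two flags are \emph{transverse} if they have the form $(gQ^-,gQ^+)$. The set of transverse pairs is $G/L$.

For a connected subgroup $V$ of $A$ or $N^\pm$, let $V_r$ be the exponential of the open ball of radius $r$ in its Lie algebra, for an inner product that is $K$-invariant and makes the root spaces orthogonal.

\subsection*{Limit cone and growth indicator}
The limit cone $\LL$ is the asymptotic cone of $\kappa(\Ga)$. The growth indicator is $\psi_\Ga(v)=\|v\|\inf_{\mathcal C}\tau_{\mathcal C}$, where $\mathcal C$ runs over open cones containing $v$ and $\tau_{\mathcal C}$ is the abscissa of convergence of $\sum_{\kappa(\ga)\in\mathcal C}e^{-s\|\kappa(\ga)\|}$. An element is \emph{loxodromic} if it is conjugate to some $me^x$ with $m\in M$ and $x\in\inte\fa^+$. The vector $x$ is its Jordan projection.

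\begin{prop}[Benoist \cite{Ben1,Ben2}, Quint \cite{Q1}]\label{prop.BQ}
\leavevmode
\begin{enumerate}
\item $\LL$ is convex with non-empty interior. The Jordan projections of the loxodromic elements of $\Ga$ generate a dense subgroup of $\fa$.
\item $\psi_\Ga$ is concave, upper semicontinuous, $\mathrm i$-invariant and positive on $\inte\LL$. It is $-\infty$ outside $\LL$, and $\delta=\max_{\|v\|=1}\psi_\Ga(v)$.
\item In each flag variety, $\Ga$ has a unique minimal closed subset, the limit set. It is Zariski dense and contains the attracting fixed points of the loxodromic elements of $\Ga$.
\end{enumerate}
\end{prop}

Finitely many $\Ga$-translates of any non-empty relatively open subset of a limit set cover that limit set. Hence every such subset is Zariski dense.

By concavity, the maximum in (2) is attained at a unique unit vector $u\in\fa^+$, and $\mathrm i u=u$. For $x\in\LL$ and $t>0$ we have $\delta+t\psi_\Ga(x)\le\psi_\Ga(u+tx)\le\delta\|u+tx\|$. Letting $t\to0$ gives
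\begin{equation}\label{eq.tan}
\psi_\Ga\le\delta\langle u,\cdot\rangle .
\end{equation}

\subsection*{Conformal measures}
Fix $v$, and let $\psi\in\fa^*$ extend to a continuous homomorphism $L\to\R$. Extend it further to $Q^\pm$, trivially on $U^\pm$. Define positive functions $w,\check w$ on $G$ by
$$
w(kq)=e^{\psi(q)}\quad(q\in Q^-),\qquad \check w(kq)=e^{-\psi(q)}\quad(q\in Q^+),
$$
for $k\in K$. A \emph{conformal system} $(\psi,\nu,\check\nu)$ consists of such a form and of probability measures $\nu$ on $G/Q^-$ and $\check\nu$ on $G/Q^+$ satisfying, for all $\ga\in\Ga$,
$$
\frac{d\ga_*\nu}{d\nu}(gQ^-)=\frac{w(g)}{w(\ga^{-1}g)},\qquad
\frac{d\ga_*\check\nu}{d\check\nu}(gQ^+)=\frac{\check w(g)}{\check w(\ga^{-1}g)} .
$$
The supports of $\nu$ and $\check\nu$ contain the limit sets. We call the system \emph{critical at $v$} if $\psi\ge\psi_\Ga$ and $\psi(v)=\psi_\Ga(v)$.

The function $w\check w$ is right $L$-invariant, and
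$$
\Omega=w\check w\cdot\nu\otimes\check\nu
$$
is a $\Ga$-invariant measure on $G/L$. When $v$ is regular, integrating the Haar measure of $MA$ against $\Omega$ gives the \emph{BMS measure} of the system. In this case $\psi\ge\psi_\Ga$ automatically \cite{Q2}.

\begin{lem}\label{lem.exist}
If $v\in\inte\LL$ or $v=u$, there is a conformal system critical at $v$.
\end{lem}
\begin{proof}
If $v\in\inte\LL$, concavity provides a form $\psi\ge\psi_\Ga$ with equality at $v$. Quint \cite{Q2} constructs a conformal measure for every form that is tangent to $\psi_\Ga$ in a regular direction. Apply this to $\psi$ and to $\psi\circ\mathrm i$.

For $v=u$ we follow \cite{Al,Q2}. The form $\psi=\delta\langle u,\cdot\rangle$ vanishes on the coroots of $L$, so it extends to $L$, and \eqref{eq.tan} holds. Patterson's construction gives a $\delta$-conformal density on the visual boundary of $X$. Over a closed cone not containing $u$, the Poincar\'e series has abscissa less than $\delta$. So the density is carried by the orbit $G/Q^-$ of the direction $u$. On this orbit, $\delta$ times the Busemann cocycle is the logarithm of the cocycle defined by $w$. This gives $\nu$. Since $\mathrm iu=u$, the same density gives $\check\nu$.
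\end{proof}

Given a conformal system and $g\in G$, define Radon measures on $U^+$ and $U^-$ by
$$
d\la_g(n)=w(gn)\,d\nu(gnQ^-),\qquad d\check\la_g(n)=\check w(gn)\,d\check\nu(gnQ^+).
$$
They are non-zero by Zariski density, and they depend continuously on $g$. They depend only on $y=\Ga g$, so we also write $\la_y$. Since $\nu$ is finite, the $\la_g$-measure of balls grows polynomially, locally uniformly in $g$. For $n\in U^+$ and $l\in L$,
\begin{equation}\label{eq.la}
\la_{gn}(B)=\la_g(nB),\qquad \la_{gl}(B)=e^{\psi(l)}\la_g(lBl^{-1}).
\end{equation}
The analogous identities hold for $\check\la$, with $-\psi$ in place of $\psi$.

\begin{lem}\label{lem.supp}
Let $b\in A$ satisfy $b^knb^{-k}\to e$ for all $n\in U^+$. If the sequence $(yb^k)_{k\ge0}$ has an accumulation point, then $e\in\supp\la_y$.
\end{lem}
\begin{proof}
Let $yb^{k_i}\to y'$, and choose a bounded open set $B$ with $\la_{y'}(B)>0$. By continuity and \eqref{eq.la}, $\la_y(b^{k_i}Bb^{-k_i})>0$ for large $i$.
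\end{proof}

\subsection*{Leafwise measures and entropy}
We use without comment that entropy is the average of the entropies of the ergodic components, and that it is unchanged by compact group extensions and finite covers. Let $\mu^V_y$ denote the leafwise measures of $\mu$ along a subgroup $V$. The following facts hold for an arbitrary discrete subgroup.

\begin{lem}[{\cite[\S7]{EL}}]\label{lem.EL}
Let $a\in A$ have unstable group $V$, and let $\mu$ be an $a$-invariant probability measure on $Y$.
\begin{enumerate}
\item For any bounded neighborhood $B$ of $e$ in $V$,
$$h_\mu(a)=\int\lim_{k\to\infty}\tfrac1k\log\mu_y^V(a^{-k}Ba^k)\,d\mu(y).$$
\item If $\mu$ is ergodic, there is a measurable partition $\eta$ with the following properties. Almost every atom is $\eta(y)=yB_y$, where $B_y$ is a bounded neighborhood of $e$ in $V$. The sets $\eta_k(y)=\eta(ya^k)a^{-k}$ decrease with $k$. The conditional measures satisfy $h_\mu(a)=-\int\log\mu_y^\eta(\eta_1(y))\,d\mu(y)$.
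\end{enumerate}
\end{lem}

\begin{prop}[{\cite[Cor.~8.8]{EL}}]\label{prop.prod}
Let $\mu$ be a finite $a$-invariant measure on $Y$, let $V$ be the unstable group of $a$, and let $T$ be a closed subgroup that centralizes $a$ and acts with almost every orbit free. Then for almost every $y$, the measure $\mu_y^{TV}$ is proportional to the image of $\mu_y^T\times\mu_y^V$ under multiplication.
\end{prop}

Suppose that $\mu$ is a $b$-invariant probability measure, with $b$ as in Lemma \ref{lem.supp}, and that $\mu_y^{U^+}\propto\la_y$ almost everywhere. Then \eqref{eq.la} and Poincar\'e recurrence give
\begin{equation}\label{eq.rate}
\lim_{k\to\infty}\tfrac1k\log\mu_y^{U^+}(b^{-k}Bb^k)=\psi(\log b).
\end{equation}
In particular, as noted in \cite{FL}, a finite BMS measure has entropy $\psi(x)$ for $\exp x$ whenever $x\in\inte\fa^+$.

\section{Entropy of diagonal flows}\label{sec.ent}

\subsection*{The upper bound}

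\begin{lem}\label{lem.sep}
Let $a\in A$ have unstable group $V$. Let $\mu$ be an ergodic $a$-invariant probability measure of entropy $h$, and let $\mu(E)>0$ and $\e>0$. There are a compact set $E'\subset E$ and numbers $r,R>0$ with the following property. For infinitely many $k$, there are $y\in E'$ and at least $e^{k(h-\e)}$ elements $n_i\in V_R$ such that
$$
yn_i\in E',\qquad yn_ia^k\in E',\qquad a^{-k}n_i^{-1}n_ja^k\notin V_r\quad(i\ne j).
$$
\end{lem}
\begin{proof}
By Lemma \ref{lem.EL}(2) and Birkhoff's theorem, $-\frac1k\log\mu_y^\eta(\eta_k(y))\to h$ almost everywhere. Choose a compact $E'\subset E$ of positive measure on which this convergence is uniform and $V_r\subset B_y\subset V_R$.

For infinitely many $k$ we have $\mu(E'\cap E'a^{-k})\ge c:=\mu(E')^2/2$. So this set has conditional measure at least $c$ in some atom $\eta(y)$ with $y\in E'$. For large $k$, it therefore meets at least $e^{k(h-\e)}$ atoms of $\eta_k$ inside $\eta(y)$. Choose a point $yn_i\in E'\cap E'a^{-k}$ in each. If $a^{-k}n_i^{-1}n_ja^k\in V_r$, then $yn_ja^k\in\eta(yn_ia^k)$, and so $i=j$.
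\end{proof}

\begin{prop}\label{prop.up}
Let $0\ne v\in\fa^+$. Every $\exp v$-invariant probability measure $\mu$ on $Y$ satisfies $h_\mu(\exp v)\le\psi_\Ga(v)$.
\end{prop}
\begin{proof}
We may assume that $\mu$ is ergodic. Apply Lemma \ref{lem.sep} with $a=\exp v$, and let $C\subset G$ be a compact set projecting onto $E'$. Write $y=\Ga g$ with $g\in C$, and $gn_ia^k\in\ga_iC$. Then $\|\kappa(\ga_i)-kv\|$ is bounded.

The indices sharing a given $\ga_i$ yield a uniformly separated subset of the compact set $V\cap C^{-1}C$, so their number is bounded. Hence $\psi_\Ga(v)\ge h_\mu(a)-\e$.
\end{proof}

\subsection*{The lower bound}

\begin{prop}\label{prop.low}
Let $v\in\inte\LL$ be a unit vector and $0<c<\psi_\Ga(v)$. Then the flow $\exp(tv)$ on $Y$ has a compact invariant set of topological entropy at least $c$.
\end{prop}
\begin{proof}
After conjugating $\Ga$, we may assume that it contains an element $\ga_0\in M\exp(\inte\fa^+)$. Fix $\e>0$ with $N^-_{2\e}N^+_\e\subset N_1^+MA_1N_1^-$, and set
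$$
W(x)=N_\e^+\,Me^xA_1\,N_\e^- .
$$

\emph{Step 1: many elements in Schottky position.} Let $v'$ be a regular unit vector and $0<c'<\psi_\Ga(v')$. We claim that $\#(\Ga\cap W(x))\ge e^{c'\|x\|}$ along a sequence $x\to\infty$ with $x/\|x\|\to v'$.

Fix $c''$ between $c'$ and $\psi_\Ga(v')$. By the definition of $\psi_\Ga$, there is such a sequence $x$ for which at least $e^{c''\|x\|}$ elements $\ga\in\Ga$ have $\|\kappa(\ga)-x\|<1$. By Zariski density and compactness, there are a finite set $F\subset\Ga$ and a compact set $D\subset N^+MAN^-$ such that both $Fk$ and $kF$ meet $D$ for every $k\in K$. So for each of these $\ga$ there are $f,f'\in F$ with
$$
f\ga f'\in De^{\kappa(\ga)}D\subset N_R^+\,Me^xA_R\,N_R^- .
$$
The inclusion holds, with $R$ independent of $x$, as soon as $x$ is far from the walls. Multiplying on both sides by a fixed large power of $\ga_0$ replaces $N_R^\pm$ by $N_\e^\pm$ and shifts $x$ by a fixed vector. The claim now follows from the pigeonhole principle.

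\emph{Step 2: concatenation.} Let $\ga_k\in\Ga\cap W(x^{(k)})$ for $k\ge1$, where all the $x^{(k)}$ are sufficiently far from the walls. By the choice of $\e$ and induction on $k$,
$$
g_k:=\ga_1\cdots\ga_k=n_k^+m_ke^{z_k}n_k^-,\qquad m_k\in M,\quad n_k^-\in N_{2\e}^-,
$$
where $g_0=e$, $z_0=0$, and
$$
\|z_{k+1}-z_k-x^{(k+1)}\|\le2,\qquad (n_k^+)^{-1}n_{k+1}^+\in e^{z_k}N_1^+e^{-z_k}.
$$
Thus $n_k^+$ converges to some $n_\infty\in N_2^+$, and $(n_k^+)^{-1}n_\infty\in e^{z_k}N_2^+e^{-z_k}$. It follows that
\begin{equation}\label{eq.shadow}
n_\infty e^{z_k}\in g_kC
\end{equation}
for a compact set $C\subset G$ independent of all choices.

Suppose that two such sequences agree up to index $k$ and continue with $\ga,\ga'\in W(x)$. Put $z=z_k+x$. By \eqref{eq.shadow}, there is a compact set $C_1$, also independent of all choices, such that
\begin{equation}\label{eq.sepa}
e^{-z}n_\infty^{-1}n_\infty'e^{z}\in N_1^+\quad\Longrightarrow\quad\ga^{-1}\ga'\in C_1 .
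\end{equation}

\emph{Step 3: steering.} Let $p$ be the orthogonal projection of $\fa$ onto $v^\perp$. The function $\psi_\Ga$ is continuous on $\inte\LL$. So we can choose unit vectors $v_1,\dots,v_s$ near $v$ such that $\psi_\Ga(v_i)>c$ and $0$ is interior to the convex hull of the $pv_i$ in $v^\perp$.

By Step 1, there are large vectors $x_i$ with directions close to $v_i$, and sets $E_i\subset\Ga\cap W(x_i)$, such that:
\begin{itemize}
\item $\#E_i\ge e^{c(\|x_i\|+2)}$;
\item $\ga^{-1}\ga'\notin C_1$ for distinct $\ga,\ga'\in E_i$;
\item $\min_i\langle z,px_i\rangle\le-3\|z\|$ for all $z\in v^\perp$.
\end{itemize}
The second condition costs only a constant factor in $\#E_i$.

Build a random sequence as follows. Given $\ga_1,\dots,\ga_k$, take the first $i$ that minimizes $\langle pz_k,px_i\rangle$, and choose $\ga_{k+1}$ uniformly in $E_i$. Then
$$\|pz_{k+1}\|^2\le\|pz_k\|^2-2\|pz_k\|+O(1),$$
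so $pz_k$ is uniformly bounded. The numbers $\langle z_k,v\rangle$ tend to infinity with bounded steps. By \eqref{eq.shadow}, the closure $Z$ of the union of the forward orbits $\{\Ga n_\infty e^{tv}:t\ge0\}$ is compact.

Since $v$ is regular, there is $t_0$ such that $tv-z\in\fa^+$ for every $z$ as in \eqref{eq.sepa} with $\langle z,v\rangle\le t-t_0$. Hence two sequences with $e^{-tv}n_\infty^{-1}n'_\infty e^{tv}\in N_1^+$ agree up to an index $k$ with $\langle z_k,v\rangle\ge t-O(1)$. An initial segment $\ga_1,\dots,\ga_k$ has probability at most $e^{-c\langle z_k,v\rangle}$.

Now split $N_2^+$ into finitely many pieces of diameter small compared with the injectivity radius along $Z$. Two orbits that start in one piece and stay close in $Y$ up to time $t$ have lifts that stay close in $G$. So every small Bowen ball of length $t$ contains $\Ga n_\infty$ with probability $O(e^{-ct})$. Thus $Z$ has topological entropy at least $c$, and so does its invariant subset $\bigcap_{t\ge0}Ze^{tv}$.
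\end{proof}

\subsection*{Almost maximal entropy}
Fix $0\ne v_0\in\fa^+$, with its groups $L$ and $U^\pm$, and a conformal system $(\psi,\nu,\check\nu)$. For $F\in C_c(G)$ put
$$
\bar F(g)=\int_{U^+}F(gn)\,d\la_g(n).
$$
By \eqref{eq.la}, $\bar F\in C_c(G/U^+)$.

\begin{prop}\label{prop.def}
Let $F_1,F_2\in C_c^\infty(G)$ and $F=F_1\bar F_2-\bar F_1F_2$, and define $f\in C_c(Y)$ by $f(\Ga g)=\sum_{\ga\in\Ga}F(\ga g)$. There are a neighborhood $O$ of $v_0$ in $\fa^+$ and a constant $C$ such that
$$
h_\mu(\exp v)+t\int f\,d\mu\le\psi(v)+C\|v-v_0\|+Ct^2
$$
for all $v\in O$, all $\exp v$-invariant probability measures $\mu$, and all $|t|\le1$. The same holds with $U^-,\check\la$ in place of $U^+,\la$.
\end{prop}
\begin{proof}
The last assertion follows by the same proof with time reversed. Put $a=\exp v$ and $S_kf(y)=\sum_{j<k}f(ya^j)$. Choose $O$ so that $\operatorname{Ad}(a)$ contracts the Lie algebra of $U^+$ by a uniform factor $\varrho<1$. Note that $\bar F=0$ and that $f$ is uniformly Lipschitz along $U^+$-orbits. Below, $C$ denotes constants independent of $v$, $\mu$ and $t$.

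\emph{Step 1: an exponential moment bound.} Let $d$ be a left-invariant Riemannian distance on $U^+$, fix $y=\Ga g$, and set
$$
\Phi_j(n)=\exp\big(-d(e,n)+tS_jf(yn)\big),\qquad n\in U^+ .
$$
These functions are $\la_y$-integrable, because $\la_y$ has polynomial growth.

We have $f(yna^j)=\sum_\ga F(\ga gna^j)$. By \eqref{eq.la} and $\bar F=0$, each summand has zero integral against $\la_y$. Each is supported in a set $n_\ga a^jU_R^+a^{-j}$, where $R$ depends only on $F$. On such a set $\log\Phi_j$ varies by at most $C(\varrho^j+|t|)$. Since $\sum_\ga|F(\ga\,\cdot)|$ is bounded,
$$
\Big|\int\Phi_j(n)f(yna^j)\,d\la_y(n)\Big|\le C(\varrho^j+|t|)\int\Phi_j\,d\la_y .
$$
Together with $e^{tf}\le1+tf+Ct^2$, this gives
$$\int\Phi_{j+1}\,d\la_y\le(1+C\varrho^j+Ct^2)\int\Phi_j\,d\la_y.$$
Hence for every compact $B\subset U^+$, and uniformly for $y$ in a compact set,
\begin{equation}\label{eq.mom}
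\int_Be^{tS_kf(yn)}\,d\la_y(n)=O\big(e^{Ct^2k}\big).
\end{equation}

\emph{Step 2: counting.} The inequality to be proved is affine in $\mu$, so we may assume that $\mu$ is ergodic. The unstable group of $a$ is $V=T\ltimes U^+$ with $T=V\cap L$. Let $e^{J}$ be the Jacobian of $\operatorname{Ad}(a^{-1})$ on $T$, so that $J\le C\|v-v_0\|$. Define measures on $V$ by
$$
\int\phi\,d\Lambda_y=\int_T\int_{U^+}\phi(sn)\,d\la_{ys}(n)\,ds .
$$
By \eqref{eq.la}, for $n\in V$,
$$
\Lambda_{yn}(B)=\Lambda_y(nB),\qquad\Lambda_y(a^kBa^{-k})=e^{-k(\psi(v)+J)}\Lambda_{ya^k}(B).
$$
The bound \eqref{eq.mom} also holds for $\Lambda_y$ and compact $B\subset V$.

Let $I=\int f\,d\mu$. Let $E$ be a set of positive measure, consisting of recurrent points, on which $S_kf/k\to I$ uniformly. Apply Lemma \ref{lem.sep}, and choose $r'$ with $V_{r'}V_{r'}^{-1}\subset V_r$. The boxes $n_ia^kV_{r'}a^{-k}$ are disjoint and lie in a fixed compact subset of $V$. On each of them $S_kf(y\,\cdot)=kI+o(k)$, since $f$ is uniformly continuous.

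The function $y'\mapsto\Lambda_{y'}(V_{r'})$ is lower semicontinuous, and it is positive on $E'$ by Lemma \ref{lem.supp}. So each box has $\Lambda_y$-measure at least a constant times $e^{-k(\psi(v)+J)}$. Comparing with \eqref{eq.mom} and letting $k\to\infty$, we get
$$
h_\mu(a)-\e-\psi(v)-J+tI\le Ct^2 .
$$
As $\e$ is arbitrary, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

Fix $0\ne v\in\fa^+$ and a conformal system $(\psi,\nu,\check\nu)$ critical at $v$. We call a finite measure $\mu$ on $Y$ \emph{balanced} if
\begin{equation}\label{eq.bal}
\int F_1\bar F_2\,d\tilde\mu=\int\bar F_1F_2\,d\tilde\mu\qquad\text{for all }F_1,F_2\in C_c^\infty(G),
\end{equation}
and the same holds with $U^-,\check\la$ in place of $U^+,\la$. The theorems will follow from the next proposition.

\begin{prop}\label{prop.rig}
Let $\mu$ be a balanced probability measure on $Y$, invariant under $M$ and $\exp v$. Then $v$ is regular, and $\mu$ is a multiple of the BMS measure of $(\psi,\nu,\check\nu)$.
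\end{prop}

Until the end of Lemma \ref{lem.reg}, $\mu$ is as in this proposition.

\subsection*{Measures in the central direction}
For $\xi\in G/Q^-$, let $T_\xi\subset G/U^-$ be the fiber over $\xi$. For $\zeta\in G/Q^+$, let $\check T_\zeta\subset G/U^+$ be the fiber over $\zeta$. The group $L$ acts simply transitively on these fibers from the right.

If $(\xi,\zeta)=(gQ^-,gQ^+)$, both fibers are identified with the coset $gL$. This gives an $L$-equivariant bijection
$$
\theta_{\xi,\zeta}:T_\xi\to\check T_\zeta,\qquad glU^-\mapsto glU^+ .
$$

\begin{lem}\label{lem.beta}
We have $\mu_y^{U^+}\propto\la_y$ almost everywhere. There are non-zero, right $M$-invariant Radon measures $\beta_\xi$ on $T_\xi$ and $\check\beta_\zeta$ on $\check T_\zeta$, defined for all $\xi\in\supp\nu$ and $\zeta\in\supp\check\nu$, such that:
\begin{enumerate}
\item $\tilde\mu=\int_{G/L}\beta_\xi\,d\Omega(\xi,\zeta)$;
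\item $(\theta_{\xi,\zeta})_*\beta_\xi=\check\beta_\zeta$ whenever $\xi$ and $\zeta$ are transverse;
\item $\ga_*\beta_\xi=\beta_{\ga\xi}$ for all $\ga\in\Ga$.
\end{enumerate}
\end{lem}
\begin{proof}
The identity \eqref{eq.bal} extends to $C_c(G)$. Given $\phi\in C_c(G/U^+)$, choose $F_2\ge0$ with $\bar F_2=1$ on $\supp\phi$, and put $\tau(\phi)=\int\phi F_2\,d\tilde\mu$. By \eqref{eq.bal}, this does not depend on $F_2$, and $\int F\,d\tilde\mu=\int\bar F\,d\tau$ for all $F\in C_c(G)$. This proves the first assertion.

It also shows that under the open embedding $g\mapsto(gQ^-,gU^+)$, the measure $\tilde\mu/(w\check w)$ is the restriction of $\nu\otimes\tau_1$, where $\tau_1=\tau/\check w$. In the same way, under $g\mapsto(gU^-,gQ^+)$ it is the restriction of $\tau_2\otimes\check\nu$ for some Radon measure $\tau_2$.

Every flag is transverse to a set of positive measure. Comparing the two descriptions, we see that $\tau_1$ vanishes over $\check\nu$-null sets and $\tau_2$ vanishes over $\nu$-null sets. Write
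$$
\tau_1=\int\check\beta_\zeta\,d\check\nu(\zeta),\qquad \tau_2=\int\beta_\xi\,d\nu(\xi).
$$
Then (1) holds. By uniqueness of disintegration, (2), (3) and $M$-invariance hold almost everywhere.

For almost every $\zeta$, the map $\xi\mapsto(\theta_{\xi,\zeta}^{-1})_*\check\beta_\zeta$ is continuous on the open set of flags transverse to $\zeta$, and it equals $\beta_\xi$ almost everywhere there. These open sets cover $G/Q^-$. So $\beta$ has a continuous version on $\supp\nu$, and likewise $\check\beta$ on $\supp\check\nu$. For these versions the identities hold everywhere.

Finally, any two flags $\xi,\xi'$ are transverse to a common $\zeta\in\supp\check\nu$. By (2),
\begin{equation}\label{eq.transport}
\beta_{\xi'}=(\theta_{\xi',\zeta}^{-1}\theta_{\xi,\zeta})_*\beta_\xi\qquad(\xi,\xi'\in\supp\nu).
\end{equation}
As $\mu\ne0$, none of these measures vanishes.
\end{proof}

\subsection*{Regular directions}

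\begin{lem}\label{lem.bms}
If $v$ is regular, then $\mu$ is a multiple of the BMS measure.
\end{lem}
\begin{proof}
Here $L=MA$. By \eqref{eq.transport}, the closed subgroup of $A$ preserving $\beta_\xi$ does not depend on $\xi$.

Let $\ga=gme^xg^{-1}\in\Ga$ be loxodromic. Its attracting point $\xi=gP^-$ lies in $\supp\nu$, and $\ga$ acts on $T_\xi/M$ as right translation by $e^x$. By Lemma \ref{lem.beta}(3), $e^x$ belongs to our subgroup. By Proposition \ref{prop.BQ}(1), the subgroup is all of $A$. So each $\beta_\xi$ is a Haar measure of $MA$, and by \eqref{eq.transport} the normalization does not depend on $\xi$.
\end{proof}

\subsection*{Singular directions}
Choose $g_0\in G$ such that $\xi_0=g_0Q^-$ and $g_0Q^+$ lie in the limit sets. Identify $T_{\xi_0}$ with $L$ by $l\mapsto g_0lU^-$. Let $\HH$ be the closed subgroup of those elements of $L$ whose left translations preserve $\beta_{\xi_0}$. Since $\beta_{\xi_0}$ is right $M$-invariant, $\HH$ contains every closed subgroup of $M$ that is normal in $L$.

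\begin{lem}\label{lem.nosimple}
The group $\HH$ contains no connected non-compact simple normal subgroup of $L$.
\end{lem}
\begin{proof}
Let $S_1$ be such a subgroup. It is normal and unimodular, so $\beta_{\xi_0}$ is also right $S_1$-invariant. By \eqref{eq.transport} and Lemma \ref{lem.beta}(1), $\mu$ is $S_1$-invariant.

Put $T=N^+\cap S_1$. Take a small $x\in\fa\cap\operatorname{Lie}(S_1)$ on which the simple roots of $S_1$ are positive. Then $v+x\in\fa^+$ and $\psi(x)=0$. The element $b=\exp(v+x)$ preserves $\mu$, and its unstable group is $TU^+$.

The group $T$ centralizes $\exp v$, and $\mu_y^T$ is Haar. By Proposition \ref{prop.prod}, $\mu_y^{TU^+}$ is the product of a Haar measure with $\mu_y^{U^+}$. Lemma \ref{lem.EL}(1) and \eqref{eq.rate} now give
$$
h_\mu(b)=\log\big|\det\operatorname{Ad}(b^{-1})|_{\operatorname{Lie}(T)}\big|+\psi(v+x)>\psi_\Ga(v+x).
$$
This contradicts Proposition \ref{prop.up}.
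\end{proof}

\begin{lem}\label{lem.reg}
The vector $v$ is regular.
\end{lem}
\begin{proof}
Suppose not. Write $L^\circ=M_0A_LS$ as an almost direct product, where $M_0\subset M$ is compact and normal in $L$, $A_L\subset A$ is central, and $S$ is semisimple without compact factors. Let $\mathfrak s$ be the Lie algebra of $S$, and let $\pi:L\to\operatorname{Aut}(\mathfrak s)$ be the adjoint action. There are two cases.

\emph{Case 1: the component of $v$ in some simple factor of $G$ is non-zero and singular.} For $n\in U^+$ and $n'\in U^-$ near $e$, define $\ell(n',n)\in L$ by
$$
n'^{-1}n\in U^+\,\ell(n',n)\,U^- .
$$
Call $(n',n)$ \emph{admissible} if $\xi=g_0nQ^-$ and $\zeta=g_0n'Q^+$ lie in the limit sets. The admissible pairs in any neighborhood of $(e,e)$ are Zariski dense in $U^-\times U^+$.

In the coordinates $l\mapsto g_0nlU^-$ and $l\mapsto g_0n'lU^+$, the map $\theta_{\xi,\zeta}$ is left multiplication by $\ell(n',n)$. Also $\ell(e,n)=\ell(n',e)=e$. Apply Lemma \ref{lem.beta}(2) to the four pairs $(e,e)$, $(e,n)$, $(n',e)$ and $(n',n)$. We get $\ell(n',n)\in\HH$ for every admissible pair.

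The map $\pi\circ\ell$ is rational, and it is not constant. Indeed, the Dynkin diagram of a simple factor is connected, so there are adjacent simple roots $\alpha,\alpha'$ with $\alpha(v)=0<\alpha'(v)$. Inside a copy of $\mathfrak{sl}_2$ attached to $\alpha'$, the map $\ell$ takes non-trivial values on the coroot of $\alpha'$. These act non-trivially on $\mathfrak g_\alpha\subset\mathfrak s$.

Let $\mathfrak h\subset\mathfrak s$ be the Lie algebra of the closed group generated by the values of $\pi\circ\ell$ at admissible pairs. There are non-trivial such values arbitrarily close to the identity, so $\mathfrak h\ne0$.

Let $J$ be the Zariski closure of the group generated by all values of $\pi\circ\ell$. Since $\ell$ is equivariant under conjugation by $L$, the Lie algebra of $J$ is an ideal of $\mathfrak s$. It contains $\mathfrak h$. By the Zariski density of the admissible pairs, $J$ normalizes $\mathfrak h$. Hence $\mathfrak h$ is an ideal of $\mathfrak s$.

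So the closure of the group $\HH_1=S\cap\HH M_0A_L$ contains a simple factor $S_1$ of $S$. As $M_0\subset\HH$ and $A_L$ is central, $[\HH_1,\HH_1]\subset\HH$. Therefore $S_1=[S_1,S_1]\subset\HH$. The group $S_1$ is normal in $L=ML^\circ$, which contradicts Lemma \ref{lem.nosimple}.

\emph{Case 2: each component of $v$ is regular or zero.} Write $G=G''\times G'$, where $G'\ne\{e\}$ is the product of the factors in which $v$ vanishes. Then $L=M''A''\times G'$, and we may take $g_0\in G''$. Each $T_\xi$ is a product with $G'$, and the maps $\theta$ do not change the $G'$-coordinate. Let $\Ga'$ be the projection of $\Ga$ to $G'$.

By Lemma \ref{lem.beta}(3) and \eqref{eq.transport}, each element of $\Ga'$ is the $G'$-component of an element of $\HH$. Since $M''\subset\HH$, taking commutators gives
$$\Delta:=[\Ga',\Ga']\subset\HH.$$
If $\Ga'$ is not discrete, then by Zariski density its closure contains a simple factor of $G'$. So does the closure of $\Delta$, contradicting Lemma \ref{lem.nosimple}.

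Thus $\Ga'$ is discrete, and $\Delta$ is a Zariski dense discrete subgroup of $G'$. Left multiplication by $\Delta$ commutes with the maps $\theta$, so it preserves every $\beta_\xi$, and hence $\tilde\mu$.

Let $C\subset G$ be a compact set of small diameter with $\tilde\mu(C)>0$. We check that $\sigma C$ injects into $Y$ for every $\sigma\in\Delta$. If $\ga=(\ga'',\ga')\in\Ga$ and $\ga\sigma C$ meets $\sigma C$, then both $\ga''$ and $\sigma^{-1}\ga'\sigma$ are close to $e$. This forces $\ga'=e$, and then $\ga=e$.

So the images of the sets $\sigma C$ all have the same positive $\mu$-measure. Since $\mu$ is finite, they all meet a fixed compact subset of $Y$. This gives a compact set $C'\subset G$ such that $\Ga\cap C'\sigma^{-1}\ne\emptyset$ for every $\sigma\in\Delta$. It follows that $\psi_\Ga\ge\psi_\Delta$ on $\fa^+\cap\operatorname{Lie}(G')$.

The function $\psi_\Delta$ is positive somewhere, by Proposition \ref{prop.BQ}. But $\psi$ vanishes on $\fa\cap\operatorname{Lie}(G')$, because it extends to $L\supset G'$. This contradicts $\psi\ge\psi_\Ga$.
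\end{proof}

Lemmas \ref{lem.reg} and \ref{lem.bms} prove Proposition \ref{prop.rig}.

\subsection*{Proof of Theorems \ref{thm.main} and \ref{thm.dir}}
Let $\mathbb S$ be the set of unit vectors in $\fa^+$. The space $\Ga\ba T^1X$ is the disjoint union of the spaces $Y/Z_K(v)$ for $v\in\mathbb S$, and the geodesic flow acts on $Y/Z_K(v)$ by $\exp(tv)$.

An invariant probability measure therefore lifts, with the same entropy, to a measure $\int\mu_v\,d\omega(v)$ on $Y\times\mathbb S$. Here $\omega$ is a probability measure on $\mathbb S$, and $\mu_v$ is invariant under $M$ and $\exp(tv)$. By Proposition \ref{prop.up}, the entropy is
\begin{equation}\label{eq.avg}
\int h_{\mu_v}(\exp v)\,d\omega(v)\le\int\psi_\Ga\,d\omega\le\delta .
\end{equation}
By concavity, $\delta$ is the supremum of $\psi_\Ga$ over $\mathbb S\cap\inte\LL$. So Proposition \ref{prop.low} shows that the topological entropy is $\delta$.

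\emph{Limits of almost maximal measures.} Consider a sequence of invariant probability measures whose entropies tend to $\delta$, with lifts $\int\mu_{n,v}\,d\omega_n(v)$. By \eqref{eq.avg} and the upper semicontinuity of $\psi_\Ga$, the measures $\omega_n$ converge to the Dirac mass at $u$.

Let $\mu$ be a limit point, against compactly supported functions, of their projections to $Y$. It has mass at most one and is invariant under $M$ and $\exp(tu)$. Take a conformal system critical at $u$ (Lemma \ref{lem.exist}). Integrate Proposition \ref{prop.def}, with $v_0=u$, over $O$ against $\omega_n$, and pass to the limit:
$$
\delta+t\int f\,d\mu\le\delta+Ct^2\qquad(|t|\le1).
$$
So $\int f\,d\mu=0$ for all the functions $f$ considered there. This says that $\mu$ is balanced.

If $\mu\ne0$, then by Proposition \ref{prop.rig}, $u$ is regular and $\mu$ is a multiple of the BMS measure of our system. That BMS measure is then finite, and $\Ga$ is of product type by Theorem \ref{thm.FL}. This proves (2). Applied to a constant sequence, it also proves the uniqueness in (1).

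\emph{Existence.} Let $\Ga$ be of product type. The existence of a measure of maximal entropy depends only on the commensurability class, so we may assume that $\Ga=\Ga_0\times\dots\times\Ga_q$.

The product of the Haar measure on $\Ga_0\ba G_0$ with finite BMS measures on the other factors is a finite BMS measure $\mathsf m$, which we normalize. Its form $\psi$ is the sum of the positive roots of $G_0$, counted with multiplicity, plus a positive multiple of the simple root of each $G_i$ with $i\ge1$. In particular, the vector dual to $\psi$ is regular.

For $x\in\inte\fa^+$, equation \eqref{eq.rate} and Proposition \ref{prop.up} give
$$
\psi(x)=h_{\mathsf m}(\exp x)\le\psi_\Ga(x)\le\psi(x).
$$
So $u$ is the direction dual to $\psi$, and $\mathsf m$ has entropy $\delta$ for $\exp(tu)$. This completes the proof of Theorem \ref{thm.main}.

For Theorem \ref{thm.dir}, the value of the entropy is given by Propositions \ref{prop.up} and \ref{prop.low}. The rest of the argument is the same, with the direction fixed at $v$ and a conformal system critical at $v$. \qed

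\subsection*{Proof of Corollary \ref{cor.cpt}}
Choose invariant probability measures on the given compact set whose entropies tend to $\delta$. By the preceding proof, their lifts accumulate on a compactly supported BMS measure. Its support contains the set of all $\Ga g$ such that $gP^-$ and $gP^+$ lie in the limit sets, so this set is compact. The main theorem of Quint \cite{Q3} says that a Zariski dense discrete subgroup with this property has the stated form. \qed

\begin{thebibliography}{BLLO}

\bibitem[Al]{Al} P. Albuquerque. \emph{Patterson-Sullivan theory in higher rank symmetric spaces.} Geom. Funct. Anal. 9 (1999), 1--28.

\bibitem[B1]{Ben1} Y. Benoist. \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires.} Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem[B2]{Ben2} Y. Benoist. \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires II.} Adv. Stud. Pure Math. 26 (2000), 33--48.

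\bibitem[BJ]{BJ} C. Bishop and P. Jones. \emph{Hausdorff dimension and Kleinian groups.} Acta Math. 179 (1997), 1--39.

\bibitem[BLLO]{BLLO} M. Burger, O. Landesberg, M. Lee and H. Oh. \emph{The Hopf-Tsuji-Sullivan dichotomy in higher rank and applications to Anosov subgroups.} J. Mod. Dyn. 19 (2023).

\bibitem[EK]{EK} M. Einsiedler and A. Katok. \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups $G$.} Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss. \emph{Invariant measures and the set of exceptions to Littlewood's conjecture.} Ann. of Math. 164 (2006), 513--560.

\bibitem[EL]{EL} M. Einsiedler and E. Lindenstrauss. \emph{Diagonal actions on locally homogeneous spaces.} Clay Math. Proc. 10 (2010), 155--241.

\bibitem[FL]{FL} M. Fr\k{a}czyk and M. Lee. \emph{Discrete subgroups with finite Bowen-Margulis-Sullivan measure in higher rank.} arXiv preprint, 2023.

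\bibitem[Ka]{Ka} S. Kadyrov. \emph{Effective uniqueness of Parry measure and exceptional sets in ergodic theory.} Monatsh. Math. 178 (2015).

\bibitem[KO]{KO} D. M. Kim and H. Oh. \emph{Relatively Anosov groups: finiteness, measure of maximal entropy, and reparameterization.} J. Reine Angew. Math. (2025).

\bibitem[KL]{KL} B. Kleiner and B. Leeb. \emph{Rigidity of invariant convex sets in symmetric spaces.} Invent. Math. 163 (2006), 657--676.

\bibitem[Kn1]{Kn1} G. Knieper. \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank $1$ manifolds.} Ann. of Math. 148 (1998), 291--314.

\bibitem[Kn2]{Kn2} G. Knieper. \emph{The uniqueness of the maximal measure for geodesic flows on symmetric spaces of higher rank.} Israel J. Math. 149 (2005), 171--183.

\bibitem[OP]{OP} J.-P. Otal and M. Peign\'e. \emph{Principe variationnel et groupes Kleiniens.} Duke Math. J. 125 (2004), 15--44.

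\bibitem[Q1]{Q1} J.-F. Quint. \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur.} Comment. Math. Helv. 77 (2002), 563--608.

\bibitem[Q2]{Q2} J.-F. Quint. \emph{Mesures de Patterson-Sullivan en rang sup\'erieur.} Geom. Funct. Anal. 12 (2002), 776--809.

\bibitem[Q3]{Q3} J.-F. Quint. \emph{Groupes convexes cocompacts en rang sup\'erieur.} Geom. Dedicata 113 (2005), 1--19.

\bibitem[Ru]{Ru} R. R\"uhr. \emph{Effectivity of uniqueness of the maximal entropy measure on $p$-adic homogeneous spaces.} Ergodic Theory Dynam. Systems 36 (2016).

\bibitem[Wi]{Wi} D. Winter. \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification.} Israel J. Math. 210 (2015), 467--507.

\end{thebibliography}
\end{document}
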